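\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks[1]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\iu}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathcal E}
\newcommand{\OO}{\mathcal O}
\newcommand{\jet}{\mathbf J}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Control of the Grushin equation from measurable sets]{Control of the Grushin equation: the minimal time for an arbitrary measurable control region}
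\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the minimal time of null-controllability of the Grushin equation for every measurable control region. Besides the distance to the degeneracy line, the formula involves the size of the region on a doubly exponential scale. In particular, the equation is null-controllable in some time if and only if a $\log\log$ integral is bounded, and every positive number is the minimal time of some dense open set. We also find the minimal time of the half-heat equation on the line for every measurable set. The positive result rests on a separation of the transverse modes on a single horizontal line and on a sharp $\log\log$ theorem for harmonic functions. The negative result rests on the propagation of smallness for a Cauchy transform of the control.
\end{abstract}
\maketitle

\section{Setting}

Set $\Omega=(-1,1)\times(0,\pi)$ and let $\omega\subset\Omega$ be measurable. Null sets play no role, so we take $\omega$ to be a Borel set. The subject of this paper is the Grushin equation
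\begin{equation}\label{eq:grushin}
\left\{\begin{array}{ll}
(\partial_t-\partial_x^2-x^2\partial_y^2)f=\mathbf 1_\omega u&\text{in }(0,T)\times\Omega,\\
f=0&\text{on }(0,T)\times\partial\Omega,\\
f(0)=f_0&\text{in }\Omega.
\end{array}\right.
\end{equation}
It is well posed in $C([0,T];L^2(\Omega))$ for $f_0\in L^2(\Omega)$ and $u\in L^2((0,T)\times\omega)$, see~\cite{BCG}. We call it \emph{null-controllable in time $T$} when every $f_0$ can be driven to $f(T)=0$ by some $u$. The \emph{minimal time} $T^*(\omega)\in[0,+\infty]$ is the infimum of such times $T$.

We write $|A|$ for the Lebesgue measure of $A$, $[y,y']$ for the segment with ends $y$ and $y'$ in either order, and $D(z,r)$ for an open disk of $\C$.

\section{Bibliographical comments}

For the heat equation, the control sets are completely known. On a smooth bounded domain, any open set works in any time~\cite{LR}, and so does any set of positive measure~\cite{AEWZ}. On $\R^n$, the sets that work are exactly the thick ones~\cite{EV,WWZZ}.

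For the Grushin equation, Beauchard, Cannarsa and Guglielmi~\cite{BCG} discovered that a vertical strip at distance $a>0$ from $\{x=0\}$ has a finite positive minimal time. Its value is $a^2/2$~\cite{BMM,BDE,ABM}. Koenig~\cite{K17} showed that $T^*=+\infty$ as soon as $\omega$ misses a horizontal strip.

The starting point of the present work is the paper of Duprez and Koenig~\cite{DK}, which gives two bounds for open sets. First, $T^*\le a^2/2$ if $\omega$ contains a neighborhood of a path that crosses $\Omega$ from bottom to top within $\{|x|\le a\}$. Second, $T^*\ge a^2/2$ if $\overline\omega$ misses a segment $(-a,a)\times\{y_0\}$. The bounds agree for a region between two graphs. Dard\'e, Koenig and Royer~\cite{DKR} extended them to the operator $\partial_x^2+q(x)^2\partial_y^2$.

Two recent preprints go further. Boulard, Hayat and Tr\'elat~\cite{BHT} find the minimal time on analytic almost-Riemannian surfaces when the exterior of a thin collar of the singular set is observed. The collar has continuous edges, and its nearer side may change along the singular set. Huang, Wang and Yu~\cite{HWY} treat, on the whole space, the strips $E_1\times\R^m$ with $E_1$ measurable and thick. In all the positive results above, $\omega$ either contains a vertical strip over a measurable set, or contains finitely many rectangles that together meet every horizontal line (every phase fiber in~\cite{BHT}).

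The half-heat equation $(\partial_t+|D_y|)f=\mathbf 1_Eu$ is the usual model for the lowest mode of~\eqref{eq:grushin}. It is never null-controllable when $E$ misses an interval~\cite{K17,Lissy}. Alphonse and Koenig~\cite{AK} proved that it is null-controllable in every time if $E$ has relative measure at least $c\exp(-Cr^{-\alpha})$ in all small balls of radius $r$, for some $\alpha<1$. They obtained necessary conditions for the powers $|D_y|^s$ with $s<1$, and left the case $s=1$ as an open problem.

\section{Main results}

Extend $\omega$ to a set $\tilde\omega\subset(-1,1)\times\R$ that is even and $2\pi$-periodic in $y$. For $s\in\R$ and an interval $I$, put
\[
m_s(y)=\big|\{x:(x,y)\in\tilde\omega,\ x^2/2<s\}\big|,\qquad \mu_s(I)=\int_I m_s(y)\dd y .
\]
Thus $\mu_s(I)$ is the area of the control region in the rectangle $\{x^2/2<s\}\times I$.

\begin{definition}\label{def:chain}
A \emph{chain of rank $N\ge1$} is a finite sequence $I_N,I_{N+1},\dots$ of compact intervals of $\R$ (points are allowed) such that consecutive intervals intersect and, for all $j$,
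\[
\mu_{s_j}(I_j)\le \exp(-e^{j}),\qquad\text{where}\quad s_j=\frac1\pi\sum_{i\ge j}|I_i| .
\]
Its \emph{depth} is $s_N$. We set
\[
\tau(\omega)=\lim_{N\to\infty}\ \sup\{\text{depths of the chains of rank }N\}\in[0,+\infty].
\]
\end{definition}

Adding points at the beginning of a chain lowers its rank, so the limit is monotone. Shrinking the first intervals of a chain gives a chain of the same rank and of any smaller depth.

Our two main results say that $T^*(\omega)=\tau(\omega)$, with no assumption on the measurable set $\omega$.

\begin{theorem}[Positive result]\label{th:pos}
If $T>\tau(\omega)$, then \eqref{eq:grushin} is null-controllable in time $T$.
\end{theorem}

\begin{theorem}[Negative result]\label{th:neg}
If $T<\tau(\omega)$, then \eqref{eq:grushin} is not null-controllable in time $T$.
\end{theorem}

They are proved in Sections~\ref{sec:pos} and~\ref{sec:neg}. The same tools give the following theorem, proved in Appendix~\ref{sec:half}. It settles in dimension one the critical case left open in~\cite{AK}.

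\begin{theorem}[Half-heat equation on the line]\label{th:half}
Let $E\subset\R$ be measurable. The minimal time of null-controllability of $(\partial_t+|D_y|)f=\mathbf 1_Eu$ in $L^2(\R)$ is
\[
\kappa(E)=\frac1\pi\lim_{N\to\infty}\ \sup_{y\in\R}\int_\R\Big(\log^+\log^+\frac1{|E\cap[y,y']|}-N\Big)_+\dd y' .
\]
\end{theorem}

The control sets of the Grushin equation can be described by similar integrals. For $b>0$, let $\mathcal F_b$ be the family, indexed by $y\in[0,\pi]$, of the functions
\[
y'\in(0,\pi)\longmapsto\log^+\log^+\frac1{|\omega\cap((-b,b)\times[y,y'])|}\in[0,+\infty].
\]

\begin{corollary}\label{cor:crit}
\begin{enumerate}
\item Equation \eqref{eq:grushin} is null-controllable in some time if and only if $\mathcal F_1$ is bounded in $L^1(0,\pi)$.
\item It is null-controllable in every time if and only if $\mathcal F_b$ is uniformly integrable for every $b>0$.
\item If $\mathcal F_b$ is uniformly integrable for $b>a$ and is not bounded in $L^1$ for $b<a$, then $T^*(\omega)=a^2/2$.
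\end{enumerate}
\end{corollary}

Between boundedness and uniform integrability lie minimal times of a new kind, which do not come from any distance.

\begin{corollary}\label{cor:any}
For every $T\in(0,+\infty)$ there is a dense open set $E\subset(0,\pi)$ such that $T^*((-1,1)\times E)=T$. The even $2\pi$-periodic extension of $E$ has minimal time $T$ for the half-heat equation.
\end{corollary}

Both corollaries are proved in Section~\ref{sec:cor}.

\section{Comments and open problems}

The formula can be understood as follows. The lowest mode of a free solution is close to $h(t+x^2/2,y)$, where $h(s,y)$ is harmonic in $s>0$. An observed point $(x,y)$ therefore bounds $h$ on the ray $\{s\ge x^2/2\}\times\{y\}$. A part of $\omega$ of area $\exp(-e^j)$ does not see functions that are much smaller than $\exp(e^j)$. Inside a channel of width $|I|$, a holomorphic function that is small on the sides must grow from $\exp(e^j)$ to $\exp(e^{j+1})$ over a length $|I|/\pi$. So a chain is a sequence of channels along which a large value of $h$ can be connected to $s=0$ without being observed.

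Duprez and Koenig~\cite[Section~4]{DK} ask for the minimal time of three polygonal regions: two disjoint rectangles, a pinched domain and a cave. In each case, let $a^2/2$ be their lower bound. For $b<a$ some rectangle $(-b,b)\times I$ misses $\omega$. For $b>a$ one has $|\omega\cap((-b,b)\times I)|\ge c_b|I|^2$ for all intervals $I\subset[0,\pi]$. By Corollary~\ref{cor:crit}, the minimal time is $a^2/2$ in all three cases.

The corollary also tells how strongly a domain may be pinched. Let $0<a<1$ and
\[
\omega=\big\{(x,y)\in\Omega:|x+a|<\exp\big(-e^{|y-\pi/2|^{-\alpha}}\big)\big\}.
\]
Then $T^*=a^2/2$ if $0<\alpha<1$, and $T^*=+\infty$ if $\alpha\ge1$.

The double logarithm is the one in Levinson's theorem on normal families, see~\cite{Koosis}. Our Lemma~\ref{lem:loglog} follows Domar's proof of that theorem~\cite{Domar}, which constructs points where the function is larger and larger. For harmonic functions under a pointwise majorant, see Logunov~\cite{Logunov}. Here we only have a weighted $L^2$ bound, the weight may vanish on a set of positive measure, and the exact depth of penetration is needed.

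The link between the Grushin equation and holomorphic functions is due to Koenig~\cite{K17}, as is the continuation of the ground state to complex frequencies. Lemma~\ref{lem:kernel} is a variant of his estimates that is uniform up to the slit. Propagating the smallness of a Cauchy transform is a classical idea in weighted polynomial approximation, see for instance~\cite{Brennan}.

We do not know for which sets null-controllability holds at the time $T=\tau(\omega)$. The operators $\partial_x^2+q(x)^2\partial_y^2$ and the half-heat equation in higher dimension are not treated either.

\section{Proof of the positive result}\label{sec:pos}

\subsection{Proof of Theorem~\ref{th:pos}}
For $n\ge1$, let $\lambda_{n,0}<\lambda_{n,1}<\cdots$ be the Dirichlet eigenvalues of $-\partial_x^2+n^2x^2$ on $(-1,1)$. Let $v_{n,k}$ be real eigenfunctions normalized in $L^2$. We write $\vec v$ for the column $(v,v')$. The following facts are checked in Appendix~\ref{sec:spec}.

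\begin{lemma}\label{lem:spec}
\begin{enumerate}
\item $\lambda_{n,k}$ increases with $n$, and $\lambda_{n,k}\ge\max\big((2k+1)n,\,2(k+1)^2\big)$.
\item $|\vec v_{n,k}|\le4\lambda_{n,k}^2$ on $[-1,1]$, and $|v_{n,k}(0)+v_{n,k}'(0)|\ge1/(2\lambda_{n,k})$.
\item There are $c_0,C_0>0$ such that $\lambda_{n,k}\le(2k+1)n+e^{-c_0n}$ when $n\ge C_0(k+1)$.
\end{enumerate}
\end{lemma}

We work with free solutions that are finite sums,
\begin{equation}\label{eq:sum}
f(t,x,y)=\sum_{n\ge1,\,k\ge0}a_{n,k}\,e^{-\lambda_{n,k}t}\,v_{n,k}(x)\sin(ny),
\end{equation}
and we first observe them for all positive times: $\OO(f)=\|f\|_{L^2((0,\infty)\times\omega)}$. The main step concerns solutions with finitely many transverse modes $k$.

\begin{prop}\label{prop:finite}
Let $S>\tau(\omega)$. There are $C$ and $M_0$ such that, if $M\ge M_0$ is an integer and $a_{n,k}=0$ for $k\ge M^2$, then for all $n,k$,
\[
|a_{n,k}|\le\exp\big(Sn+4\lambda_{n,k}^{2/3}+CM^3\log M\big)\,\OO(f).
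\]
\end{prop}

The cost of $K=M^2$ modes is thus about $\exp(K^{3/2})$, while the other modes decay at rate at least $K^2$. This allows an argument in the spirit of~\cite{LR}.

\begin{proof}[Proof of Theorem~\ref{th:pos}]
Fix $\tau(\omega)<S<T_1<T_2<T$. For $f$ as in~\eqref{eq:sum}, let
\[
t_k=T_1(k+1)^{-1/4},\qquad Y=\max_{n,k}|a_{n,k}|e^{-t_k\lambda_{n,k}} .
\]
Let $(n,k)$ achieve the maximum and let $\lambda=\lambda_{n,k}$. With a large constant $A$ to be chosen, put
\[
M=\lceil A\sqrt{k+1}\,\rceil,\qquad K=M^2,\qquad t'=2T_1K^{-1/4}\le2A^{-1/2}t_k .
\]
Let $g$ be the part of $f(t'+\cdot)$ made of the modes $k'<K$. For $k'\ge K$ we have $t_{k'}\le t'/2$ and $\lambda_{n',k'}\ge K(n'+k'+1)$. Hence, if $A$ is large,
\[
\OO(g)\le\OO(f)+Y\sum_{n'\ge1,\,k'\ge K}e^{-t'\lambda_{n',k'}/2}\le\OO(f)+e^{-T_1K^{7/4}}Y .
\]
Since $n\le\lambda/(k+1)$ and $k+1\le\lambda^{1/2}$, we also have, for large $A$,
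\[
(t_k-t')\lambda-Sn\ge c\lambda^{7/8},\qquad c=(T_1-S)/2 .
\]
Proposition~\ref{prop:finite}, applied to $g$, gives
\[
Y\le\exp\big(-c\lambda^{7/8}+4\lambda^{2/3}+CK^{3/2}\log K\big)\big(\OO(f)+e^{-T_1K^{7/4}}Y\big).
\]
As $K\ge A^2$, we can fix $A$, independently of $f$, so that the coefficient of $Y$ on the right is at most $1/2$. The coefficient of $\OO(f)$ is then bounded, because $K\le4A^2\lambda^{1/2}$. So $Y\le C\OO(f)$, and by summing over $(n,k)$,
\begin{equation}\label{eq:infinite}
\|f(T_2)\|_{L^2(\Omega)}\le C\,\OO(f)\le C'\big(\|f\|_{L^2((0,T)\times\omega)}+\|f(T)\|_{L^2(\Omega)}\big).
\end{equation}
By density, this holds for all free solutions.

By duality~\cite[Theorem~2.44]{Coron}, it remains to prove $\|f(T)\|\le C\|f\|_{L^2((0,T)\times\omega)}$. If this fails, there are free solutions $f_j$ with $\|f_j(T)\|=1$ and $\|f_j\|_{L^2((0,T)\times\omega)}\to0$. By~\eqref{eq:infinite}, a subsequence of $f_j(T_2)$ has a weak limit. Let $g$ be the free solution that starts from this limit. The semigroup is compact, so $\|g(T-T_2)\|=1$. Also $g=0$ on $(0,T-T_2)\times\omega$, so $\OO(g)=0$ by analyticity in time. Then \eqref{eq:infinite} gives $g(T_2)=0$. The semigroup is injective, so $g=0$, a contradiction.
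\end{proof}

\subsection{Proof of Proposition~\ref{prop:finite}}
We need two lemmas. The first one is about harmonic functions. Definition~\ref{def:chain} makes sense for any family of measurable functions $m_s\colon\R\to[0,2]$ that is nondecreasing in $s$ and vanishes for $s\le0$. We call such a family \emph{admissible} and write $\tau$ for the resulting number.

\begin{lemma}\label{lem:loglog}
Let $(m_s)$ be admissible and $S>\tau$. There is $C$ with the following property. Let $p\ge1$, $y_0\in\R$, and let $h$ be harmonic with bounded gradient on $\{s>0\}$. If
\[
\int_{y_0-S}^{y_0+S}m_s(y)^{2p}\,|h(s,y)|^2\dd y\le1\qquad\text{for all }0<s<2S,
\]
then $|\nabla h(S,y_0)|\le C^p$.
\end{lemma}

The second lemma extracts information from a measurable subset of one horizontal line. It concerns the equation
\begin{equation}\label{eq:ode}
v''=(\zeta x^2-\lambda)v,\qquad\lambda,\zeta\in\C,
\end{equation}
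which $v_{n,k}$ solves with $(\lambda,\zeta)=(\lambda_{n,k},n^2)$. Let $U_{\lambda,\zeta}(x,x')$ be the matrix that maps $\vec v(x')$ to $\vec v(x)$. It is entire in $(\lambda,\zeta)$. If $\zeta=\nu^2$, $R=2+|\nu|+|\lambda|$ and $x,x'\in[-2,2]$, then
\begin{equation}\label{eq:transfer}
\|U_{\lambda,\zeta}(x,x')\|\le CR^2\exp\Big(|\Re\nu|\,\Big|\int_{x'}^x|\xi|\dd\xi\Big|+R^{1/2}|x-x'|\Big).
\end{equation}
Indeed, $Z=(R^{1/2}v,\ v'+\nu xv)$ satisfies $Z_1'=-\nu xZ_1+R^{1/2}Z_2$ and $Z_2'=\nu xZ_2+(\nu-\lambda)R^{-1/2}Z_1$. So the logarithmic derivative of $|Z|$ has modulus at most $|x\Re\nu|+R^{1/2}$.

Given a large integer $M$, we set
\begin{gather*}
K=M^2,\qquad L=M^3,\qquad d=2M^3,\qquad\zeta_k(\lambda)=\frac{\lambda^2}{(2k+1)^2},\\
\Pi(\zeta)=\prod_{n=1}^L(\zeta-n^2),\qquad Q_\lambda(\zeta)=\Pi(\zeta)\prod_{k<K}\big(\zeta-\zeta_k(\lambda)\big)^M .
\end{gather*}
The polynomial $Q_\lambda$ has degree $d$. For $k<K$, it vanishes at $(\lambda_{n,k},n^2)$ if $n\le L$, and it almost vanishes there if $n>L$.

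For a set $X$ of measure $m>0$ we put $\Lambda=d/m\ge d/2$. We write $\EE(\lambda)$ for any quantity of the form $\Lambda^{Cd}e^{C|\lambda|^{1/2}}$, with $C$ independent of $M$, $X$ and $\lambda$. Note that $(1+|\lambda|)^{Cd}\le\EE(\lambda)$. The norm $\|P\|$ of a polynomial, or of a row of polynomials, is the largest modulus of its coefficients.

\begin{lemma}\label{lem:line}
Let $M$ be larger than an absolute constant, and let $X\subset(-1,1)$ have measure $m>0$. There is $x_0\in X$ with the following property. For each $\lambda\in\C$ and each row $P=(P_0,P_1)$ of polynomials of degree less than $d$, there is a linear form $b_{\lambda,P}$ on $L^2(X)$, entire in $\lambda$ and linear in $P$, such that:
\begin{enumerate}
\item $\|b_{\lambda,P}\|\le\|P\|\,\EE(\lambda)\,e^{|\Re\lambda|/d^2}$;
\item if $v_\zeta$ solves \eqref{eq:ode} and $\vec v_\zeta(x_0)=\mathbf c$ does not depend on $\zeta$, then the entire function $\zeta\mapsto b_{\lambda,P}(v_\zeta)-P(\zeta)\mathbf c$ is divisible by $Q_\lambda$.
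\end{enumerate}
\end{lemma}

These lemmas are proved in Sections~\ref{sec:line} and~\ref{sec:loglog}.

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
Constants may depend on $\omega$ and $S$, but not on $M$. Let $\omega_y=\{x:(x,y)\in\tilde\omega\}$ and $o(y)=\|f(\cdot,\cdot,y)\|_{L^2((0,\infty)\times\omega_y)}$. The function $o$ is even and $2\pi$-periodic, and $\int_0^\pi o^2=\OO(f)^2$. Put
\begin{equation}\label{eq:psi}
\psi(\lambda)=\exp(-2\lambda^{2/3}),\quad\text{so that}\quad|\psi(\lambda)|\le\exp(-|\lambda|^{2/3})\ \text{ for }\Re\lambda>0 .
\end{equation}

Let $X\subset\omega_y$. Suppose that $P_\lambda$ is a row as in Lemma~\ref{lem:line}, holomorphic in $\Re\lambda>0$, with
\begin{equation}\label{eq:Pbound}
\|P_\lambda\|\le\EE(\lambda)\,|\psi(\lambda)|\,e^{-\Re\lambda/d^2}.
\end{equation}
Then $b_\lambda=b_{\lambda,P_\lambda}$ satisfies $\|b_\lambda\|\le\Lambda^{Cd}/|1+\lambda|$. By the Paley--Wiener theorem, $b_\lambda(v)=\int_0^\infty\!\int_Xu(t,x)e^{-\lambda t}v(x)\dd x\dd t$ for some $u$ with $\|u\|_{L^2}\le\Lambda^{Cd}$. Testing $f$ against $u$ gives
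\begin{equation}\label{eq:test}
\Big|\sum_{n,k}a_{n,k}\sin(ny)\,\beta_{n,k}\Big|\le\Lambda^{Cd}o(y),\qquad\beta_{n,k}=b_{\lambda_{n,k}}(v_{n,k}).
\end{equation}
We use this with two choices of $P_\lambda$. For $n>L$ and $k<K$, Lemma~\ref{lem:spec} gives $\lambda_{n,k}\le2Kn$, and therefore
\begin{equation}\label{eq:high}
\lambda_{n,k}^{1/2}\le2n,\qquad\lambda_{n,k}/d^2\le n,\qquad\lambda_{n,k}^{2/3}\le2M^{1/3}n .
\end{equation}

\smallskip\noindent\emph{First step: isolating one mode on one line.}
Fix $\eta>0$ with $S-\eta>\tau(\omega)$, and fix $k_0<K$. Let $0<s<2S$ and $y$ be such that $m_s(y)>0$. Take $X=\{x\in\omega_y:x^2/2<s\}$, so that $m=m_s(y)$ and $x_0^2/2<s$.

For $\Re\lambda>0$ and $k<K$, let $\Delta_k$ be the closed disk of center $\zeta_k(\lambda)$ and radius $\varrho=\min(1,|\lambda|^2)/(100K^3)$. These disks are disjoint and do not contain $0$. On $\Delta_k$ there is a branch of $\sqrt\zeta$ equal to $\lambda/(2k+1)$ at the center, and it stays within distance $1$ of this value. Define the row
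\[
\Phi_\lambda(\zeta)=e^{-(s+\eta)\sqrt\zeta}\,(1,1)\,U_{\lambda,\zeta}(0,x_0)\ \text{ on }\Delta_{k_0},\qquad\Phi_\lambda=0\ \text{ on the other }\Delta_k .
\]
By~\eqref{eq:transfer}, $|\Phi_\lambda|\le\EE(\lambda)e^{-\eta\Re\lambda/(2K)}$. With $\tilde Q=Q_\lambda/\Pi$, the polynomial of degree less than $MK$ that agrees with $\Phi_\lambda$ to order $M$ at each $\zeta_k(\lambda)$ is given by Hermite's formula:
\[
H_\lambda(\zeta)=\frac1{2\pi\iu}\oint_{\partial\Delta_{k_0}}\frac{\tilde Q(\zeta')-\tilde Q(\zeta)}{(\zeta'-\zeta)\,\tilde Q(\zeta')}\,\Phi_\lambda(\zeta')\dd\zeta' .
\]
It is holomorphic in $\lambda$, and $|\tilde Q|\ge\varrho^{d/2}$ on the contour. So $P_\lambda=\psi(\lambda)\lambda^d\,\Pi H_\lambda$ satisfies~\eqref{eq:Pbound} when $M$ is large.

If $n\le L$, then $n^2$ is a root of $Q_\lambda$ and of $P_\lambda$, so $\beta_{n,k}=0$. Let now $n>L$, $k<K$, $\lambda=\lambda_{n,k}$ and $\mathbf c=\vec v_{n,k}(x_0)$. The function
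\[
\zeta\longmapsto b_\lambda(v_\zeta)-\psi(\lambda)\lambda^d\,\Pi(\zeta)\Phi_\lambda(\zeta)\mathbf c
\]
vanishes to order $M$ at the center of $\Delta_k$. By~\eqref{eq:transfer}, \eqref{eq:high} and Lemma~\ref{lem:spec}(2), it is bounded on $\Delta_k$ by $\Lambda^{Cd}e^{Cn}$. By Lemma~\ref{lem:spec}(3), $|n^2-\zeta_k(\lambda)|\le3ne^{-c_0n}\le\varrho e^{-c_0n/2}$. For large $M$ and $c=c_0/4$, the Schwarz lemma gives
\begin{equation}\label{eq:schwarz}
\big|\beta_{n,k}-\delta_{k,k_0}\gamma_ne^{-(s+\eta)n}\big|\le\Lambda^{Cd}e^{-cMn}.
\end{equation}
Here, with $\lambda=\lambda_{n,k_0}$,
\[
\gamma_n=\psi(\lambda)\lambda^d\,\Pi(n^2)\big(v_{n,k_0}(0)+v_{n,k_0}'(0)\big),\qquad|\gamma_n|\ge\psi(\lambda).
\]
Note that $\gamma_n$ does not depend on $s$, $y$ or $x_0$.

\smallskip\noindent\emph{Second step: the frequencies $n>L$.}
Set
\[
h(s,y)=\sum_{n>L}\gamma_na_{n,k_0}e^{-(s+\eta)n}\sin(ny),\qquad\mathcal R=\sum_{n>L,\,k<K}|a_{n,k}|e^{-cMn}.
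\]
The function $h$ is harmonic. By~\eqref{eq:test} and~\eqref{eq:schwarz}, for some $p=Cd$,
\[
m_s(y)^p\,|h(s,y)|\le d^p\,(o(y)+\mathcal R)\qquad(0<s<2S,\ y\in\R).
\]
Lemma~\ref{lem:loglog} yields $|\partial_yh(S-\eta,y)|\le d^{Cd}(\OO(f)+\mathcal R)$ for all $y$. We take Fourier coefficients. Since $k_0$ is arbitrary,
\begin{equation}\label{eq:highest}
|a_{n,k}|\le d^{Cd}\,\frac{e^{Sn}}{\psi(\lambda_{n,k})}\,\big(\OO(f)+\mathcal R\big)\qquad(n>L,\ k<K).
\end{equation}
Inserting this in the definition of $\mathcal R$ and using~\eqref{eq:high}, we find
\[
\mathcal R\le\exp\big(CM^3\log M-cM^4/2\big)\big(\OO(f)+\mathcal R\big).
\]
So $\mathcal R\le\OO(f)$ for large $M$, and \eqref{eq:highest} proves the proposition for $n>L$.

\smallskip\noindent\emph{Third step: the frequencies $n\le L$.}
Since $\tau(\omega)<\infty$, we have $|\omega|>0$. So there is a set $B\subset(0,\pi)$ of positive measure on which $|\omega_y|$ is bounded below. Let $y\in B$ and $X=\omega_y$, so that $\Lambda\le Cd$. Fix $n_0\le L$ and $k_0<K$. Put $\theta=2(S+1)/(2k_0+1)$ and
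\[
P_\lambda(\zeta)=\psi(\lambda)^2e^{-\theta\lambda}\,\frac{\Pi(\zeta)}{\zeta-n_0^2}\prod_{k<k_0}\big(\zeta-\zeta_k(\lambda)\big)^M\int_{-1}^1v_{n_0,k_0}(x)\,(1,0)\,U_{\lambda,n_0^2}(x,x_0)\dd x .
\]
By~\eqref{eq:transfer}, $\|P_\lambda\|\le\EE(\lambda)|\psi(\lambda)|^2e^{-\theta\Re\lambda}$. As $\theta/2\ge d^{-2}$, \eqref{eq:Pbound} holds.

For $n\le L$ we have $\beta_{n,k}=P_{\lambda_{n,k}}(n^2)\vec v_{n,k}(x_0)$. This vanishes if $n\ne n_0$. By orthogonality of the $v_{n_0,k}$, it also vanishes if $n=n_0$ and $k\ne k_0$. For $\lambda=\lambda_{n_0,k_0}$, Lemma~\ref{lem:spec} gives $\zeta_k(\lambda)-n_0^2\ge1/K$ when $k<k_0$, and $\theta\lambda\le\theta\lambda_{L,k_0}\le Cd$. Hence
\[
|\beta_{n_0,k_0}|\ge d^{-Cd}\,\psi(\lambda_{n_0,k_0})^2 .
\]
For $n>L$ we claim that
\[
|\beta_{n,k}|\le d^{Cd}\,\psi(\lambda_{n,k})\,e^{-(S+1)n}.
\]
If $k\ge k_0$, this follows from Lemma~\ref{lem:line}(1), because $\theta\lambda_{n,k}/2\ge(S+1)n$. If $k<k_0$, then $b_\lambda(v_\zeta)$ vanishes to order $M$ at $\zeta_k(\lambda)$. As in~\eqref{eq:schwarz} we get $|\beta_{n,k}|\le d^{Cd}e^{-cMn}$, which is enough by~\eqref{eq:high}.

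By~\eqref{eq:highest}, the terms $n>L$ in~\eqref{eq:test} thus contribute at most $d^{Cd}\OO(f)$. Therefore
\[
|a_{n_0,k_0}\sin(n_0y)|\le d^{Cd}\,\psi(\lambda_{n_0,k_0})^{-2}\big(o(y)+\OO(f)\big).
\]
We square and integrate over $B$. Since $\inf_{n\ge1}\int_B\sin^2(ny)\dd y>0$, the proof is complete.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:line}}\label{sec:line}
Let $A=x^{-2}(\partial_x^2+\lambda)$, so that \eqref{eq:ode} reads $Av=\zeta v$. We shall recover the derivatives at one point of any solution of $Q_\lambda(A)w=0$ from its values on $X$, by a formula that is entire in $\lambda$. All constants in this proof are absolute.

\smallskip\noindent\emph{First step: the point $x_0$.}
There is $x_0\in X$ with $|x_0|\ge m/4$ and
\begin{equation}\label{eq:density}
|X\cap(x_0-r,x_0+r)|\ge mr/16\qquad(0<r\le1).
\end{equation}
Otherwise, a compact subset of $X\setminus(-m/4,m/4)$ of measure greater than $m/4$ would be covered by finitely many intervals $I\subset(-2,2)$ with $|X\cap I|<m|I|/32$. We may assume that no point lies in three of them. Their total length is then at most $8$, a contradiction. We set $r_0=\Lambda^{-20}$ and $J=[x_0-r_0,x_0+r_0]$.

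\smallskip\noindent\emph{Second step: the equation $Q_\lambda(A)w=0$ on $J$.}
Let $\nu_1^2,\dots,\nu_d^2$ be the roots of $Q_\lambda$. They satisfy $|\nu_i|\le|\lambda|+d$ and $|\Re\nu_i|\le|\Re\lambda|+d$. We have
\[
x^{2d}Q_\lambda(A)=\mathcal L_d\cdots\mathcal L_1=\partial_x^{2d}+\sum_{j<2d}q_j(x)\partial_x^j,\qquad\mathcal L_i=\Big(\partial_x-\frac{2i-2}x\Big)^2+\lambda-\nu_i^2x^2,
\]
and the $q_j$ are polynomials in $\lambda$.

For $\xi\in\C$ with $|\xi|\ge1$, write $e^{-\xi x}\mathcal L_ie^{\xi x}=\xi^2(1+\mathcal T_i)$. Around a point of $J$, take $d+1$ disks whose radii decrease from $m/16$ to $m/32$ in equal steps. By Cauchy's inequalities, $\mathcal T_i$ maps the bounded holomorphic functions on one disk to those on the next, with norm at most $C(d+|\lambda|)^2/(m^2|\xi|)$. Let
\[
\Theta=C_1(d+|\lambda|)^3/m^2
\]
with $C_1$ large. For $|\xi|=\Theta/4$ these norms are at most $1/d$, so $|\xi^{2d}+\sum q_j\xi^j|\le e|\xi|^{2d}$ on $J$. Hence $|q_j|\le e(\Theta/4)^{2d-j}$, and $\sum_{j<2d}|q_j|\Theta^j\le\Theta^{2d}$.

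Let $\jet_xw=(w^{(j)}(x))_{j<2d}$ and $\jet=\jet_{x_0}$. We give $\C^{2d}$ the norm $\|\mathbf a\|=\max_j\Theta^{-j}|a_j|$. Let $\mathcal S_\lambda$ be the space of solutions of $Q_\lambda(A)w=0$ on $J$. For $w\in\mathcal S_\lambda$ we have $\|\partial_x\jet_xw\|\le\Theta\|\jet_xw\|$, so
\begin{equation}\label{eq:near}
\|\jet_xw-\jet w\|\le\big(e^{\Theta|x-x_0|}-1\big)\|\jet w\| .
\end{equation}

If $P$ is a row of polynomials of degree less than $d$ and $w$ is smooth, then
\begin{equation}\label{eq:ell}
(P_0(A)w)(x_0)+(P_1(A)w)'(x_0)=\ell_{\lambda,P}(\jet w),\qquad\|\ell_{\lambda,P}\|\le\Theta^{Cd}\|P\|,
\end{equation}
where the linear form $\ell_{\lambda,P}$ is polynomial in $\lambda$. The bound follows from Cauchy's inequalities on the same disks, applied to the Taylor polynomial of $w$.

When $\Theta|x-x_0|$ is large, we need a better bound than~\eqref{eq:near}. For $w\in\mathcal S_\lambda$, let $w_0=w$ and $w_i=(A-\nu_i^2)w_{i-1}$. Then $w_d=0$ and
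\[
w_{i-1}''=(\nu_i^2x^2-\lambda)w_{i-1}+x^2w_i .
\]
By~\eqref{eq:transfer}, the transfer matrices of these equations are bounded by $\Theta e^{g|x-x'|}$, where $g=C(|\Re\lambda|+d+|\lambda|^{1/2})$. By Duhamel's formula, the numbers $W_i=\sup_Je^{-g|x-x_0|}|w_i|$ satisfy $W_{i-1}\le\Theta(|\vec w_{i-1}(x_0)|+W_i)$. Together with~\eqref{eq:ell}, this gives
\begin{equation}\label{eq:far}
|w(x)|\le\Theta^{Cd}e^{g|x-x_0|}\|\jet w\|\qquad(x\in J).
\end{equation}

\smallskip\noindent\emph{Third step: approximate derivatives.}
Let $0<r\le r_0$. Cut $X\cap(x_0-r,x_0+r)$ into $4d$ consecutive pieces of equal measure and keep every second piece. By~\eqref{eq:density}, we get sets $X_0,\dots,X_{2d-1}$ whose measures and mutual distances are at least $mr/(64d)$.

Define $D_r\colon L^2(X)\to\C^{2d}$ as follows. The entry of index $j$ of $D_rw$ is the mean over $X_0\times\dots\times X_j$ of $j!\,w[\xi_0,\dots,\xi_j]$, where the bracket denotes the divided difference. This operator does not depend on $\lambda$, and
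\[
\|D_r\|\le\big(Cd^2/(mr)\big)^{2d}.
\]
By the Hermite--Genocchi formula, if $w$ is smooth, this entry is the mean of $w^{(j)}$ for a probability measure on $[x_0-r,x_0+r]$.

Let $V(\lambda)\colon\C^{2d}\to\mathcal S_\lambda$ be the inverse of $\jet$, and let $E_r(\lambda)=1-D_rV(\lambda)$. This matrix is entire in $\lambda$. By~\eqref{eq:near} and~\eqref{eq:far},
\begin{equation}\label{eq:E}
\|E_r\|\le\tfrac12\ \text{ if }\Theta r\le\tfrac14,\qquad\|E_r\|\le(\Theta/r)^{Cd}e^{gr}\ \text{ in all cases.}
\end{equation}

\smallskip\noindent\emph{Fourth step: correcting the error at smaller scales.}
Let $r_i=r_0e^{-i/(4d)}$ and
\[
B(\lambda)=\sum_{i\ge0}E_{r_0}(\lambda)\cdots E_{r_{i-1}}(\lambda)\,D_{r_i}.
\]
We have $\|D_{r_i}\|\le\Lambda^{Cd}e^{i/2}$ and $\sum r_i\le5dr_0$. Call $i$ \emph{bad} if $\Theta r_i>1/4$.

Suppose that a bad index exists. Then $4C_1(d+|\lambda|)^3>d^2\Lambda^{18}$. For large $d$, this implies $|\lambda|\ge\Lambda^6$ and $\Theta\le|\lambda|^4$. So there are at most $Cd\log|\lambda|$ bad indices, and each satisfies $\|E_{r_i}\|\le|\lambda|^{Cd}e^{gr_i}$. Moreover $d^2\log^2|\lambda|\le4|\lambda|^{1/3}\log^2|\lambda|\le C|\lambda|^{1/2}$.

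Whether or not there are bad indices, \eqref{eq:E} therefore gives
\[
\|E_{r_0}\cdots E_{r_{i-1}}\|\le2^{-i}\exp\big(C|\lambda|^{1/2}+5dr_0g\big).
\]
For large $d$ we have $5dr_0g\le|\Re\lambda|/d^2+1+|\lambda|^{1/2}$. As $e^{1/2}<2$, the series converges locally uniformly, $B$ is entire, and
\[
\|B(\lambda)\|\le\EE(\lambda)\,e^{|\Re\lambda|/d^2}.
\]
Since $D_{r_i}V=1-E_{r_i}$, the series for $BV$ telescopes to the identity. In other words, $B(\lambda)w=\jet w$ for all $w\in\mathcal S_\lambda$.

Set $b_{\lambda,P}=\ell_{\lambda,P}\circ B(\lambda)$. Then (1) holds, because $\Theta^{Cd}\le\EE(\lambda)$. For (2), the identity $Av_\zeta=\zeta v_\zeta$ gives $P(\zeta)\mathbf c=\ell_{\lambda,P}(\jet v_\zeta)$. So the function in (2) equals $\ell_{\lambda,P}\big((B-\jet)v_\zeta\big)$. Differentiating the same identity gives $(A-\zeta)^{j+1}\partial_\zeta^jv_\zeta=0$. Thus $\partial_\zeta^jv_\zeta\in\mathcal S_\lambda$ whenever $\zeta$ is a root of $Q_\lambda$ of multiplicity greater than $j$. This proves (2).\qed

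\subsection{Proof of Lemma~\ref{lem:loglog}}\label{sec:loglog}
We may assume that $h$ is real. Then $F=\partial_sh-\iu\partial_yh$ is a bounded holomorphic function of $z=s+\iu y$, and $|F|=|\nabla h|$. We first turn the $L^2$ bound on $h$ into a bound for $F$ on suitable lines.

\begin{lemma}\label{lem:wall}
Let $G\ge1$, and let $\rho>0$ be smaller than a constant that depends only on $G$. Let $J\subset[y_0-S,y_0+S]$ be a compact interval with $|J|\le1$ and $\mu_s(J)\ge\rho$. There is an interior point $y_*$ of $J$ such that, for $\max(s,2\rho)\le\sigma<2S-\rho$,
\[
|F|\le\rho^{-30Gp}\ \text{ on }D(\sigma+\iu y_*,2\rho)\quad\Longrightarrow\quad|F(\sigma+\iu y_*)|\le\rho^{-15p}.
\]
\end{lemma}

\begin{proof}
The set $E=\{y\in J:m_s(y)\ge\rho/2\}$ has measure at least $\rho/4$. For $s\le\sigma'<2S$ we have $\|h(\sigma',\cdot)\|_{L^2(E)}\le(2/\rho)^p$.

Among the compact intervals $J'\subset J$ with $0<|J'|\le\rho^2$, choose one that maximizes $|E\cap J'|/|J'|^{1/2}$. By covering $J$ with at most $2\rho^{-2}$ subintervals of length $\rho^2$, we see that the maximum is at least $\rho^2/8$. With $\delta=|J'|$, it follows that $\delta\ge|E\cap J'|\ge\rho^4/64\ge\rho^5$. Let $y_*$ be the center of $J'$, and let $\nu$ be the normalized Lebesgue measure on $E\cap J'$. By maximality, $\nu(I)\le(|I|/\delta)^{1/2}$ for every interval $I$.

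We claim that, for $y\in D(y_*,\delta)$ and $\alpha\in\C$,
\[
\log|y-\alpha|\le C+\int\log|y'-\alpha|\dd\nu(y').
\]
If $|\alpha-y_*|\ge\delta$, then $|y-\alpha|\le4|y'-\alpha|$ for $y'\in J'$. Otherwise $|y-\alpha|\le2\delta$, and $\int\log^+(\delta/|y'-\alpha|)\dd\nu\le\int_0^\infty(2e^{-u})^{1/2}\dd u$. This proves the claim. By factorization and Jensen's inequality, a polynomial $R$ of degree at most $l$ therefore satisfies
\[
\sup_{D(y_*,\delta)}|R|\le C^l\|R\|_{L^2(\nu)}.
\]

Let $\sigma'\in[\sigma,\sigma+\rho]$. The function $g=h(\sigma',\cdot)$ extends holomorphically to $D(y_*,\rho)$, with
\[
g'(y)=\tfrac\iu2\big(F(\sigma'+\iu y)-\overline{F(\sigma'+\iu\bar y)}\big),\qquad|g'|\le\rho^{-30Gp}.
\]
Since $\delta\le\rho^2$, its Taylor polynomial of degree $l=\lceil30Gp\rceil$ differs from $g$ by at most $1$ on $D(y_*,\delta)$. Hence, on that disk,
\[
|g|\le1+C^l\big(1+\rho^{-5/2}(2/\rho)^p\big)\le\rho^{-4p}.
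\]
By Cauchy's inequalities, on the segment $[\sigma,\sigma+\rho]\times\{y_*\}$ we have
\[
|h|\le\rho^{-4p},\qquad|\partial_yh|\le\rho^{-4p-5},\qquad|\partial_s^2h|=|\partial_y^2h|\le2\rho^{-4p-10}.
\]
Taylor's formula on this segment gives $|\partial_sh(\sigma,y_*)|\le2\rho^{-4p-1}+\rho^{-4p-9}$, and the lemma follows.
\end{proof}

\noindent\emph{Choice of the parameters.}
Choose an integer $q\ge2$ and $\eta\in(0,1)$ such that
\[
S':=\frac q{q+2}S-2\eta>\tau .
\]
Choose $N$ such that all chains of rank $N$ have depth less than $S'$. Put $w=\eta/(q+2)$ and $G=e^q$. With $N_0\ge N+q+\pi S/w+1$ large, put $\rho_i=\exp(-e^{N_0+qi})$, so that $\rho_{i+1}=\rho_i^G$. None of these choices depends on $h$, $p$ or $y_0$. It is enough to derive a contradiction from the assumption $|F(S+\iu y_0)|\ge\rho_0^{-30p}$.

\smallskip\noindent\emph{A sequence of large values.}
Starting from $z_0=S+\iu y_0$ and $\sigma_0=S$, we construct points $z_i$ and numbers $\sigma_i\ge\eta$ such that, with $y_i=\Im z_i$,
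\begin{equation}\label{eq:induction}
|F(z_i)|\ge\rho_i^{-30p},\qquad|\Re z_i-S|\le S-\sigma_i,\qquad|y_i-y_0|\le S-\sigma_i .
\end{equation}
We stop at step $i$ in two cases:
\begin{enumerate}
\item[(a)] $\sigma_i\le2\eta$;
\item[(b)] $\sigma_i>2\eta$, and one of the intervals $[y_i-w,y_i]$, $[y_i,y_i+w]$ has $\mu_{\sigma_i-\eta}$-measure at most $\rho_i$. We call this interval $J_i$.
\end{enumerate}
Otherwise, there are $y_i-w\le\alpha<y_i<\beta\le y_i+w$ with
\[
\mu_{\sigma_i-\eta}([\alpha,y_i])=\mu_{\sigma_i-\eta}([y_i,\beta])=\rho_i .
\]
We set
\[
J_i=[\alpha-2\rho_i,\beta+2\rho_i],\qquad\sigma_{i+1}=\sigma_i-\frac{q+2}\pi|J_i|,\qquad\ell=\frac{q+2}\pi(\beta-\alpha).
\]
Then $\mu_{\sigma_i-\eta}(J_i)\le10\rho_i$. For large $N_0$ we also have $\max(\ell+2\rho_i,|J_i|)\le\sigma_i-\sigma_{i+1}\le\eta$.

Suppose that $|F|\le\rho_i^{-30Gp}$ on the $2\rho_i$-neighborhood of $\{|s-\Re z_i|\le\ell\}\times[\alpha,\beta]$. Lemma~\ref{lem:wall} gives $\alpha<y_-<y_i<y_+<\beta$ such that $|F|\le\rho_i^{-15p}$ on the two sides $y=y_\pm$ of the rectangle $\{|s-\Re z_i|\le\ell\}\times[y_-,y_+]$. In a half-strip of width $a$, the harmonic measure of the end, seen from a point at distance $\ell$ from it, is at most $\frac4\pi e^{-\pi\ell/a}$. So the two other sides have total harmonic measure at most $3e^{-q-2}<1/(2G)$ at $z_i$. As $\log|F|$ is subharmonic, we get $|F(z_i)|<\rho_i^{-15p-15p}$, which contradicts~\eqref{eq:induction}.

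This neighborhood therefore contains a point $z_{i+1}$ with $|F(z_{i+1})|>\rho_{i+1}^{-30p}$. It satisfies~\eqref{eq:induction}, and $J_i$ contains both $y_i$ and $y_{i+1}$. Since $F$ is bounded, the construction stops at some step $i=l$.

\smallskip\noindent\emph{The chain.}
List each of $J_0,\dots,J_{l-1}$ exactly $q$ times, in this order. In case (b), add $\lfloor\pi(\sigma_l-\eta)/w\rfloor$ copies of $J_l$. Number this list $I_N,I_{N+1},\dots$. Consecutive intervals intersect. If $I_j$ is a copy of $J_i$, then
\[
s_j\le(\sigma_i-\sigma_l)+(\sigma_l-\eta)=\sigma_i-\eta,\qquad j\le N+qi+q+\pi S/w\le N_0+qi-1 .
\]
So $\mu_{s_j}(I_j)\le10\rho_i\le\exp(-e^j)$, and the list is a chain of rank $N$. In both cases its depth is at least
\[
\frac q{q+2}(S-\sigma_l)+\sigma_l-2\eta\ge S'.
\]
This contradicts the choice of $N$.\qed

\section{Proof of the negative result}\label{sec:neg}

\subsection{Proof of Theorem~\ref{th:neg}}
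Only the ground states are used here. We normalize them as $v_n=v_{n,0}/v_{n,0}(0)$ and write $\lambda_n=\lambda_{n,0}$. Recall the function $\psi$ from~\eqref{eq:psi}. The next lemma provides a bounded substitute for the Cauchy kernel.

\begin{lemma}\label{lem:kernel}
Let $T,S>0$. For $0\le t\le T$ and $|x|<1$, the function
\[
k_{t,x}(z)=\sum_{n\ge1}\psi(n)\,v_n(x)\,e^{-\lambda_nt+nz},\qquad\Re z<0,
\]
extends holomorphically to the complement of the slits $[x^2/2,+\infty)+2\pi\iu\Z$. The extension is bounded for $\Re z\le S$, uniformly in $t$ and $x$.
\end{lemma}

The second lemma says that smallness propagates along chains.

\begin{lemma}\label{lem:prop}
Let $(m_s)$ be admissible, $0<T_1<S<\tau$ and $\eps>0$. There is $y_0\in\R$ such that $|\Psi(T_1+\iu y_0)|\le\eps$ for every function $\Psi$ on $\{\Re z<S\}$ with the following two properties:
\begin{enumerate}
\item $\Psi(z)=0$ for $\Re z<0$;
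\item for every $\sigma\le S$ and every bounded open interval $J$, there is a holomorphic function $g$ on $\{\Re z<\sigma,\ \Im z\in J\}$ with $|g|\le1$ and $|\Psi-g|\le\mu_\sigma(J)^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:neg}]
Let $T<T_1<S<\tau(\omega)$, and assume that \eqref{eq:grushin} is null-controllable in time $T$. Controls can then be chosen with $\|u\|\le C\|f_0\|$.

Let $z_0=T_1+\iu y_0$ with $y_0\in\R$. By Lemma~\ref{lem:spec}, $\lambda_n-n$ is bounded and $\|v_n\|_{L^2}\ge cn^{-2}$. So there is $f_0$, bounded in $L^2(\Omega)$ independently of $y_0$, whose scalar product with $v_n(x)\sin(ny)$ equals $e^{\lambda_nT-nz_0}/(2\iu\psi(n))$ for all $n$. Take a control for $f_0$, reverse the time, and extend it as an odd function of $y$ to $\omega'=\tilde\omega\cap\{|y|<\pi\}$. By Duhamel's formula, the resulting function $u$ satisfies
\[
\int_0^T\!\!\int_{\omega'}u(t,x,y)\,v_n(x)\,e^{-\lambda_nt-\iu ny}\dd x\dd y\dd t=\frac{e^{-nz_0}}{\psi(n)}\qquad(n\ge1).
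\]
For $\Re z<S$, define
\[
\Psi_0(z)=\int_0^T\!\!\int_{\omega'}u(t,x,y)\,k_{t,x}(z-\iu y)\dd x\dd y\dd t .
\]
The integrand is defined almost everywhere, and $\Psi_0$ is bounded. For $\Re z<0$ we have $\Psi_0(z)=\sum_{n\ge1}e^{n(z-z_0)}=e^z/(e^{z_0}-e^z)$.

Given $\sigma$ and $J$, remove from $\omega'$ the points with $x^2/2<\sigma$ and $y\in J+2\pi\Z$. The slits of the remaining points avoid $\{\Re z<\sigma,\ \Im z\in J\}$, so the integral over these points is bounded and holomorphic there. By the Cauchy--Schwarz inequality, it differs from $\Psi_0$ by at most $C\mu_\sigma(J)^{1/2}$. Hence, for some $c>0$ independent of $y_0$, the function
\[
\Psi(z)=c\big((e^{z_0}-e^z)\Psi_0(z)-e^z\big)
\]
has both properties of Lemma~\ref{lem:prop}. But $|\Psi(z_0)|=ce^{T_1}$ for every choice of $y_0$. This contradicts that lemma with $\eps=c$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:kernel}}
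Let $\Gamma=\{\nu\in\C:\Re\nu\ge n_1+\frac12+|\Im\nu|^{1/2}\}$, where $n_1$ is a large integer. On $\Gamma$, $e^{\Re\nu}$ grows faster than any power of $|\nu|$.

The even solution of $-v''+\nu^2x^2v=(\nu+\rho)v$ with $v(0)=1$ is $e^{-\nu x^2/2}w(x)$, where
\[
w=\sum_{j\ge0}(-\rho)^j\mathcal K^j1,\qquad\mathcal Kg(x)=\int_0^xe^{\nu\xi^2}\int_0^\xi e^{-\nu\xi'^2}g(\xi')\dd\xi'\dd\xi .
\]
By induction, $|\mathcal K^j1(x)|\le2^{-j}e^{x^2\Re\nu}$ on $[-1,1]$.

In $\mathcal K1(1)$, the part $\xi\le1/2$ is $O(e^{\Re\nu/4})$. For $\xi\ge1/2$, the inner integral equals $\frac12\sqrt{\pi/\nu}+O(e^{-\xi^2\Re\nu})$. Two integrations by parts in $\int_{1/2}^1e^{\nu\xi^2}\dd\xi$ then give
\[
\mathcal K1(1)=\tfrac{\sqrt\pi}4\,\nu^{-3/2}e^\nu(1+o(1))\qquad(\nu\to\infty,\ \nu\in\Gamma).
\]
For $|\rho|\le|\nu|^{-2}$ we have $|w(1)-1+\rho\mathcal K1(1)|\le|\rho|^2e^{\Re\nu}$. By Rouch\'e's theorem, if $n_1$ is large, the equation $w(1)=0$ has exactly one root $\rho(\nu)$ in this disk. This root is holomorphic in $\nu$ near $\Gamma$. The same inequality shows that $|\rho(\nu)|\le C|\nu|^{3/2}e^{-\Re\nu}$, so the corresponding function $w_\nu$ satisfies $|w_\nu|\le C|\nu|^{3/2}$ on $[-1,1]$.

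For an integer $n>n_1$, the ground state is even and $0\le\lambda_n-n\le e^{-c_0n}<n^{-2}$. Hence $\lambda_n=n+\rho(n)$ and $v_n=e^{-nx^2/2}w_n$.

The terms $n\le n_1$ of $k_{t,x}$ are entire and bounded for $\Re z\le S$. The other terms add up to $k(z-t-x^2/2)$, where
\[
k(z)=\sum_{n>n_1}b(n)e^{nz},\qquad b(\nu)=\psi(\nu)\,w_\nu(x)\,e^{-\rho(\nu)t},\qquad|b(\nu)|\le C|\nu|^{3/2}e^{-|\nu|^{2/3}}.
\]
For $\Re z<0$ and $0<\Im z<2\pi$, the residue theorem gives Lindel\"of's formula
\[
k(z)=\int_{\partial\Gamma}\frac{b(\nu)\,e^{\nu z}}{e^{2\pi\iu\nu}-1}\dd\nu .
\]
On $\partial\Gamma$ we have $|e^{2\pi\iu\nu}-1|\ge c\max(1,e^{-2\pi\Im\nu})$. So, for $\Re z\le S$ and $0<\Im z<2\pi$, the integrand is bounded by $C|\nu|^{3/2}\exp(-|\nu|^{2/3}+S|\nu|^{1/2})$. The integral is thus holomorphic and uniformly bounded there, and this holds for every $S$. We conclude by $2\pi\iu$-periodicity.\qed

\subsection{Proof of Lemma~\ref{lem:prop}}
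\noindent\emph{First step: propagation in one half-strip.}
Let $J$ be an open interval of length $w$, and let $g$ be holomorphic with $|g|\le1$ on $\{\Re z<\sigma,\ \Im z\in J\}$. Let $y,y'\in J$ and $t'\le t\le\sigma-w$. Assume that $|g(s+\iu y')|\le\delta\le1$ for all $s\le t'$. We claim that, with an absolute constant $c>0$,
\begin{equation}\label{eq:strip}
|g(s+\iu y)|\le\delta^{\,\beta}\quad\text{for all }s\le t,\qquad\beta=c\,\frac{\dist(y,\partial J)}w\,e^{-\pi(t-t')/w}.
\end{equation}

By scaling, assume $J=(0,\pi)$. Let $s_1\le t'-\pi/2$. On the rectangle $\{|s-s_1|<\pi/2,\ 0<y<y'\}$, the maximum principle gives $\log|g|\le\cos(s-s_1)\frac{\sinh y}{\sinh\pi}\log\delta$. The same argument applies for $y>y'$. Hence
\[
\log|g(s_1+\iu y)|\le\frac{\sin y}{\sinh\pi}\log\delta\qquad(0<y<\pi).
\]
Now take $s_1=t'-\pi/2$. On $(s_1,\sigma)\times(0,\pi)$, the maximum principle gives
\[
\log|g(s+\iu y)|\le\frac{\sin y}{\sinh\pi}\,\frac{\sinh(\sigma-s)}{\sinh(\sigma-s_1)}\log\delta .
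\]
These two bounds imply~\eqref{eq:strip}.

\smallskip\noindent\emph{Second step: preparing the chain.}
Fix $0<\theta<\theta'<1$ and $\eta>0$ with $\theta S-2\eta\ge T_1$. Let $i_0$ be a large integer. Below, $o(1)$ refers to $i_0\to\infty$ and is uniform in everything else. Take a chain $(I_j)$ of rank $i_0^2$ and of depth exactly $S$.

Suppose that $|I_j|>j^{-2/3}$ for some $j$, and let $j_1$ be the first such index. We then replace all the intervals from $I_{j_1}$ on by $\lceil\pi s_{j_1}j_1^{2/3}\rceil$ copies of one subinterval of $I_{j_1}$. We choose it so that it meets the previous interval, if there is one, and so that the copies have total length $\pi s_{j_1}$. In all cases, we extend the sequence by infinitely many copies of a point of its last interval. Consecutive intervals still intersect, $s_{i_0^2}=S$, and
\begin{equation}\label{eq:weakchain}
|I_j|\le2j^{-2/3},\qquad\mu_{s_j}(I_j)\le\exp\big(-e^{\,j-\pi Sj^{2/3}}\big).
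\end{equation}

For $i\ge i_0$, let $J_i$ be the union of the $I_j$ with $i^2\le j<(i+1)^2$, and let $y_i$ be the midpoint of this interval. Put $\sigma_i=s_{i^2}$ and $d_i=\sigma_i-\sigma_{i+1}$. Then
\[
\pi d_i\le(2i+1)|J_i|,\qquad d_i\le2i^{-1/3}.
\]
Call $i$ \emph{active} if $d_i\ge i^{-2}$; in that case $|J_i|\ge i^{-3}$. There are finitely many active indices, and the sum of $d_i$ over the other indices is at most $2/i_0$. For active $i$, set
\[
t_i=\theta\sum_{i'\ge i,\ i'\text{ active}}d_{i'}-\eta\ \le\ \sigma_i-\eta .
\]

\smallskip\noindent\emph{Third step: induction along the chain.}
Let $\eps_i=\exp(-e^{\theta'i^2})$. We claim that, if $i_0$ is large, then for every active $i$,
\begin{equation}\label{eq:claim}
|\Psi(s+\iu y_i)|\le\eps_i\qquad\text{for all }s\le t_i .
\end{equation}
For the last active index we have $t_i\le d_i-\eta<0$, so $\Psi$ vanishes on this ray.

Let $i<i'$ be consecutive active indices, and assume \eqref{eq:claim} for $i'$. Let $J$ be the interior of $J_i\cup\dots\cup J_{i'}$, and put $w=|J|$ and $\sigma=\sigma_{i'+1}$. Then
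\[
w/\pi\le\sigma_i-\sigma\le d_i+d_{i'}+2/i_0=o(1).
\]
So $w\le1$ and $t_i\le\sigma-w$. By~\eqref{eq:weakchain} and since $\theta'<1$, we have $\mu_\sigma(J)^{1/2}\le\eps_{i+1}$.

Let $g$ be given by property (2). Then $|g(s+\iu y_{i'})|\le2\eps_{i+1}$ for $s\le t_{i'}$. Moreover,
\[
\pi(t_i-t_{i'})/w=\pi\theta d_i/w\le\theta(2i+1),\qquad\dist(y_i,\partial J)\ge i^{-3}/2 .
\]
By~\eqref{eq:strip}, for $s\le t_i$,
\[
|\Psi(s+\iu y_i)|\le\eps_{i+1}+2\exp\big(-c\,i^{-3}e^{(\theta'-\theta)(2i+1)}e^{\theta'i^2}\big)\le\eps_i .
\]
This proves~\eqref{eq:claim}.

For the first active index $i$, we have $t_i\ge\theta(S-2/i_0)-\eta\ge T_1$ and $\eps_i\le\eps$ when $i_0$ is large. We take $y_0=y_i$, which does not depend on $\Psi$.\qed

\section{Computation of the minimal time by integrals}\label{sec:cor}

Let $\mu=m(y)\dd y$ with $0\le m\le2$. For $y\in\R$ and $u>0$, consider the closed interval
\[
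I_y(u)=\{y':\mu([y,y'])\le\exp(-e^u)\}.
\]
It contains $y$, it decreases with $u$, and $\mu(I_y(u))\le2\exp(-e^u)$. By Fubini's theorem,
\begin{align*}
\kappa(\mu)&:=\frac1\pi\lim_{N\to\infty}\sup_y\int_\R\Big(\log^+\log^+\frac1{\mu([y,y'])}-N\Big)_+\dd y'\\
&\phantom{:}=\frac1\pi\lim_{N\to\infty}\sup_y\int_N^\infty|I_y(u)|\dd u .
\end{align*}
This number does not change when $\mu$ is multiplied by a positive constant.

\begin{lemma}\label{lem:kappa}
\begin{enumerate}
\item If $\mu_s=\mu$ for all $s>0$, then $\tau=\kappa(\mu)$.
\item For the family associated with $\omega$, we have $\kappa(\mu_{1/2})\le\tau(\omega)$ and, for all $r>0$,
\[
\min\big(r,\kappa(\mu_r)\big)\le\tau(\omega)\le r+\kappa(\mu_r).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a chain of rank $N\ge3$ and a point $y$ in its last interval. The interval $\bigcup_{i\ge j}I_i$ contains $y$ and has $\mu$-measure at most $\exp(-e^{j-1})$. So $I_j\subset I_y(j-1)$, and the depth is at most $\frac1\pi\int_{N-2}^\infty|I_y(u)|\dd u$. Conversely, the intervals $I_y(j+1)\cap[y-R,y+R]$, $N\le j\le R$, form a chain. As $R\to\infty$, its depth tends to a limit at least $\frac1\pi\int_{N+1}^\infty|I_y(u)|\dd u$.

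(2) A chain for the constant family $\mu_r$ is a chain for $\omega$ if its depth is at most $r$, or if $r=1/2$. This gives the lower bounds. In a chain for $\omega$, the intervals with $s_j\ge r$ form a chain for the constant family $\mu_r$, and the other intervals contribute less than $r$ to the depth. This gives the upper bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:crit}]
Let $r=b^2/2$. If $\mu_r=0$, then $\kappa(\mu_r)=+\infty$ and the functions of $\mathcal F_b$ are infinite. Otherwise, for large $N$, only the points with $|y'-y|<2\pi$ contribute to the integral that defines $\kappa(\mu_r)$. By symmetry we may take $y\in[0,\pi]$. Folding $y'$ into $[0,\pi]$ does not increase $\mu_r([y,y'])$. So the integral over $\R$ lies between the integral over $(0,\pi)$ and four times that integral.

It follows that $\kappa(\mu_r)<\infty$ exactly when $\mathcal F_b$ is bounded in $L^1$, and that $\kappa(\mu_r)=0$ exactly when $\mathcal F_b$ is uniformly integrable. The three statements now follow from Lemma~\ref{lem:kappa}(2) and from $T^*=\tau$.
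\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:any}]
For $i\ge1$, let $J_i=[1+4^{-i},\,1+2\cdot4^{-i}]$, $u_i=\pi T4^i$ and $\eps_i=\exp(-e^{u_i})$. Let $G_i$ be the union of the open intervals of center $j2^{-l}$ and radius $\eps_i4^{-l}$, for $j\in\Z$ and $l\ge0$. For an interval $I$ of length at most $1$,
\[
\eps_i|I|^2/4\le|G_i\cap I|\le4\eps_i .
\]
Let $E$ be $(0,\pi)$ with the point $1$ and all the sets $J_i\setminus G_i$ removed. It is open and dense. Let $\mu$ be the Lebesgue measure on its even periodic extension. For $\omega=(-1,1)\times E$, each $\mu_r$ with $r>0$ is a positive multiple of $\mu$. So $\tau(\omega)=\kappa(\mu)$ by Lemma~\ref{lem:kappa}(2), and it remains to show that $\kappa(\mu)=T$.

If $i$ is large and $y\in J_i$, then $J_i\subset I_y(u)$ for $u\le u_i-1$. Hence $\int_N^\infty|I_y(u)|\dd u\ge(u_i-1-N)4^{-i}$, which tends to $\pi T$ as $i\to\infty$. So $\kappa(\mu)\ge T$.

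Conversely, let $u\ge N$ with $N$ large, $I=I_y(u)$ and $\gamma=2\exp(-e^u)$. The interval $I$ meets at most one copy of $[1,3/2]$, and by symmetry we may assume that it is $[1,3/2]$ itself.

Suppose that $I$ meets at least two of the $J_i$, and let $i$ be the smallest index involved. Then $I$ contains the gap of length $4^{-i}/2$ below $J_i$. So $4^{-i}\le2\gamma$ and $|I|\le4\gamma$. If $I$ meets no $J_i$, then $|I|\le\gamma$. If it meets exactly one, then
\[
|I|\le\gamma+\min\big(4^{-i},\,2\sqrt{\gamma/\eps_i}\big).
\]
In this last case the index $i$ depends on $y$ but not on $u$, because the $I_y(u)$ are nested. For $u\ge u_i+1$ we have $2\sqrt{\gamma/\eps_i}\le3\exp(-e^u/4)$. Hence, uniformly in $y$ as $N\to\infty$,
\[
\int_N^\infty|I_y(u)|\dd u\le\sup_i\,(u_i+1-N)_+4^{-i}+o(1)\le\pi T+o(1).\qedhere
\]
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:spec}}\label{sec:spec}
Statement (1) follows from the min-max principle, by comparison with the harmonic oscillator on $\R$ and with $-\partial_x^2$ on $(-1,1)$.

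For (2), write $v=v_{n,k}$ and $\lambda=\lambda_{n,k}$. We have $|v|\le\|v'\|_{L^2}\le\lambda^{1/2}$. Since $v'$ vanishes somewhere and $n\le\lambda$, we also have $|v'|\le\|v''\|_{L^1}\le2\lambda^2$. Next, the function $v'^2+(\lambda-n^2x^2)v^2$ has derivative $-2n^2xv^2$ and is nonnegative at $x=1$. As $v^2$ is even, Heisenberg's inequality gives
\[
v'(0)^2+\lambda v(0)^2\ge\int_{-1}^1x^2v^2\dd x\ge\frac1{4\|v'\|_{L^2}^2}\ge\frac1{4\lambda}.
\]
By parity, one of $v(0)$ and $v'(0)$ is zero, and the lower bound follows.

For (3), let $h_j$ be the normalized Hermite functions. Mehler's formula with parameter $1/3$ gives $\sum_j3^{-j}h_j(\xi)^2\le e^{-\xi^2/2}$. Let $W$ be the span of the functions $h_j(\sqrt n\,x)$, $j\le k$. Then
\[
\int_{|x|>1/2}\phi^2\dd x\le C3^ke^{-n/8}\|\phi\|_{L^2(\R)}^2\qquad(\phi\in W).
\]
The operator $H=-\partial_x^2+n^2x^2$ maps $W$ to itself, with norm $(2k+1)n$. Fix $\chi\in C_c^\infty(-1,1)$ equal to $1$ on $[-1/2,1/2]$. For a real unit vector $\phi\in W$,
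\[
\langle H\chi\phi,\chi\phi\rangle=\langle H\phi,\chi^2\phi\rangle+\|\chi'\phi\|^2\le(2k+1)n\big(1+C3^ke^{-n/8}\big),
\]
and $\|\chi\phi\|^2\ge1-C3^ke^{-n/8}$. The min-max principle, applied to $\chi W$, gives (3).\qed

\section{Proof of Theorem~\ref{th:half}}\label{sec:half}
We use the admissible family $m_s=\mathbf 1_E$ for $s>0$. By Lemma~\ref{lem:kappa}, $\tau=\kappa(E)$.

\smallskip\noindent\emph{The case $T>\tau$.}
Choose $S>\tau$ and $\eta>0$ with $S+\eta<T$. Let $f(t)=e^{-t|D_y|}f_0$. The function $h(s,y)=\int_\eta^{2\eta}f(s+t,y)\dd t$ is harmonic with bounded gradient in $s>0$. Lemma~\ref{lem:loglog} with $p=1$ gives
\[
|\partial_sh(S,y_0)|^2\le C\int_0^{2S+2\eta}\!\!\int_{E\cap[y_0-S,y_0+S]}|f|^2\dd y\dd t .
\]
Integrating in $y_0$, we obtain
\[
\|f(S+\eta)-f(S+2\eta)\|\le C\big(\|f\|_{L^2((0,T)\times E)}+\|f(T)\|\big).
\]
The left-hand side controls the frequencies $|\xi|\ge1$ of $f(S+\eta)$, and $\|f(T)\|$ controls the others. So $\|f(S+\eta)\|$ satisfies the same bound.

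Since $\tau<\infty$, chains made of a single interval show that $E$ is thick: $|E\cap I|$ is bounded below over all intervals $I$ of some fixed length. For thick sets, Alphonse and Martin~\cite{AM} proved that the half-heat equation is approximately null-controllable with uniform cost. This means that for all $T',\eps>0$ there is $C$ such that
\[
\|e^{-T'|D_y|}g\|\le C\|e^{-t|D_y|}g\|_{L^2((0,T')\times E)}+\eps\|g\|\qquad(g\in L^2(\R)).
\]
We apply this with $g=f(S+\eta)$, $T'=T-S-\eta$ and $\eps$ small. It gives $\|f(T)\|\le C\|f\|_{L^2((0,T)\times E)}$, which is equivalent to null-controllability.

\smallskip\noindent\emph{The case $T<\tau$.}
Let $T<T_1<S<\tau$ and $z_0=T_1+\iu y_0$. Assume that null-controllability holds in time $T$. Control the datum with Fourier transform $-\mathbf 1_{\xi>0}(1+\xi)^2e^{\xi(T-z_0)}$ and reverse the time. We get $u\in L^2((0,T)\times E)$, bounded independently of $y_0$, with
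\[
\int_0^T\hat u(t,\xi)\,e^{-t\xi}\dd t=(1+\xi)^2e^{-\xi z_0}\qquad\text{for almost every }\xi>0 .
\]
For $\Re z<0$, let $k(z)=\int_0^\infty(1+\xi)^{-2}e^{\xi z}\dd\xi$. Rotating the path to $\pm\iu\R_+$ extends $k$ to $\C\setminus[0,+\infty)$, with $|k(z)|\le C/(1+|\Im z|)$. So
\[
\Psi_0(z)=\int_0^T\!\!\int_Eu(t,y)\,k(z-t-\iu y)\dd y\dd t
\]
is bounded. By Plancherel's theorem, it equals $1/(z_0-z)$ for $\Re z<0$. If $\sigma>0$, removing the points $y\in J$ from the integral makes it holomorphic on $\{\Im z\in J\}$ and changes it by at most $C|E\cap J|^{1/2}$. Thus, for some $c>0$ independent of $y_0$, the function
\[
\Psi(z)=c\,\frac{(z_0-z)\Psi_0(z)-1}{S+1+\iu y_0-z}
\]
has both properties of Lemma~\ref{lem:prop}. Since $|\Psi(z_0)|=c/(S+1-T_1)$ for every $y_0$, this contradicts that lemma.\qed

\end{document}
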